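\documentclass[aps,preprint]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb E}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\begin{document}
\title{\bf Proof of the nodal domain law in the chaotic half-circular billiard with a periodically rough wall}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the random wave law for nodal domains of the exact wave functions of a deterministic chaotic billiard. The billiard is a half-circle whose wall carries dispersing teeth of fixed shape and angular period $2\pi/q$. We let $q\to\infty$ and consider all levels up to a wave number $K$, where $q\ll K\le q^{1+o(1)}$. For all but a vanishing fraction of these levels, the wave function $\Psi_N$ converges locally to Berry's Gaussian wave, and its number of nodal domains obeys $\aleph_N/N\to\nu$, where $\nu$ is the Nazarov--Sodin constant. The joint distribution of the areas and perimeters of the domains also converges to that of the Gaussian wave. No average over walls or over superpositions of states is taken.
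\end{abstract}
\maketitle

Blum, Gnutzmann and Smilansky \cite{BGS} proposed the number $\aleph_N$ of nodal domains of the $N$th wave function as a test of quantum chaos. Bogomolny and Schmit \cite{BS} predicted $\aleph_N/N\to0.0624$ for chaotic billiards. Savytskyy, Hul and Sirko \cite{SHS} measured a rough half-circular cavity up to $N=435$ and obtained the extrapolated value $0.058\pm0.006$. The theory behind these numbers has two steps. Chaotic wave functions are first replaced by Berry's wave \cite{Berry}, the centered Gaussian field $F$ with covariance $J_0(|z-z'|)$. Its domains are then counted.

Nazarov and Sodin \cite{NS} proved that $F$ has a positive density of nodal domains, which we denote by $\nu/4\pi$. Simulations give $\nu\simeq0.0589$ \cite{BK}, and explicit bounds are discussed in \cite{IR,Bourgain}. Much less is known about the first step. Bourgain \cite{Bourgain}, Buckley and Wigman \cite{BW} and Ingremeau \cite{Ingremeau} justified it on the flat torus, for suitably chosen combinations of highly degenerate states. For chaotic billiards, the published results known to us give $\aleph_N\to\infty$ along almost all levels \cite{JZ,Hezari}, far below the predicted linear growth.

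In this paper we prove the first step, and with it the linear law with its exact constant, for almost all levels of an explicit family of rough half-circular billiards. The limit is a joint one: the teeth become finer as the energy grows.

Let $w$ be positive, even, continuous and $2\pi$-periodic. Assume that it is smooth on $[-\pi,\pi]$, with $w''>0$ there. The billiard is
\begin{equation}
\Omega_q=\{0<\theta<\pi,\ r<R(\theta)\},\qquad R(\theta)=1+q^{-1}w(q\theta),
\end{equation}
with Dirichlet boundary conditions. For large $q$ the rough wall consists of dispersing arcs, as in a Sinai billiard. Its root mean square slope does not depend on $q$. For example, $w(x)=1+0.1345x^2$ on $[-\pi,\pi]$ gives the roughness $\tilde k\simeq0.488$ of the cavity in \cite{SHS}. For a wall with $M$ harmonics, Frahm and Shepelyansky \cite{FS} place the onset of Shnirelman ergodicity at $N\sim M^2/\tilde k^2$. The levels $N\gg q^2$ studied here lie above the corresponding scale.

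Let $k_N^2$ be the eigenvalues and $\Psi_N$ the real wave functions, with mean square one. If an eigenvalue is degenerate, we use a basis adapted to the symmetry of the wall, as described below. For a point $P$ chosen uniformly in $\Omega_q$, with polar unit vectors $e_r,e_\theta$, put
\[
F_N(z)=\Psi_N\big(P+(z_1e_r+z_2e_\theta)/k_N\big).
\]
Let $D_0$ be the nodal domain of $F$ that contains the origin.

\medskip\noindent{\bf Theorem.} {\it Let $q\to\infty$, $K/q\to\infty$ and $\log K/\log q\to1$. There are sets $\mathcal G_q$, containing a fraction $1-o(1)$ of the levels with $k_N\le K$, such that for every choice of $N\in\mathcal G_q$:

(i) $F_N$ converges in distribution to $F$, in $C^2$ on every disc;

(ii) $\aleph_N/N\to\nu$;

(iii) the distribution of $(k_N^2|D|,\,k_N|\partial D|)$ over the nodal domains $D$ of $\Psi_N$ converges weakly to the probability measure
\[
\varphi\mapsto\frac{4\pi}{\nu}\,\E\Big[\frac{\varphi(|D_0|,|\partial D_0|)}{|D_0|}\,;\ D_0\ {\rm bounded}\Big].
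\]}

At fixed accuracy this covers a power-law range. For every $\delta>0$ there are $C,\epsilon>0$ such that, whenever $Cq\le K\le q^{1+\epsilon}$, at most a fraction $\delta$ of the levels $k_N\le K$ have $|\aleph_N/N-\nu|>\delta$. Otherwise, counterexamples with $C\to\infty$ and $\epsilon\to0$ would contradict (ii).

The proof uses two separated scales. A tooth is many wavelengths wide, so it scatters according to geometrical optics and mixes the angular momenta. The cavity is much larger still, so the phases acquired between collisions behave as independent variables. The description by a wall matrix and a diagonal matrix of phases follows \cite{FS}. Averaging over such phases is familiar from quantum graphs \cite{graphs}. The use of the observation point as a source of randomness is due to Bourgain \cite{Bourgain}.

We write $m=K/q$, so that every fixed power of $m$ is $q^{o(1)}$. The symbol $\lesssim$ allows a constant depending only on $w$. By comparison with half-discs of radii $1$ and $1+O(1/q)$,
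\begin{equation}\label{weyl}
N=(1+o(1))\,|\Omega_q|k_N^2/4\pi\qquad(k_N\ge q).
\end{equation}
We may therefore discard $o(K^2)$ levels. By a diagonal argument we may do so for countably many conditions.

We first expand the wave functions in circular waves. Odd reflection turns them into wave functions of the full billiard $B_q=\{r<R(\theta)\}$. Its states split into sectors $j$ modulo $q$, defined by $u(r,\theta+2\pi/q)=e^{2\pi ij/q}u(r,\theta)$. In each sector choose an orthogonal eigenbasis with $u(r,-\theta)=\overline{u(r,\theta)}$ and $\int_{B_q}|u|^2=4\pi$. The functions ${\rm Im}\,u$ with $0<j<q/2$, together with the odd states of the sectors $0$ and $q/2$, form our basis for $\Omega_q$. For $0<j<q/2$ we have $\Psi_N=(1+o(1))\,{\rm Im}\,u/\sqrt2$. In the unit disc,
\begin{equation}\label{exp}
u=\sqrt{2\pi k}\sum_{n\in\mathbb Z}c_nJ_{|l_n|}(kr)e^{il_n\theta},\qquad l_n=j+nq,\quad c_n\in\mathbb R.
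\end{equation}
Put
\[
\kappa=k/q,\quad\alpha=j/q,\quad t_n=\alpha+n,\quad s_n=t_n/\kappa,\quad L_n=\sqrt{1-s_n^2}.
\]
The channel $n$ is {\it open} if $|s_n|<1$ and {\it closed} otherwise. There are $d=2\kappa+O(1)$ open channels. Vectors and matrices are indexed by them, and $L={\rm diag}(L_n)$.

For $x>|l_n|$, Debye's formula \cite{Olver} reads
\begin{equation}\label{debye}
J_{|l_n|}(x)=\sqrt{2/\pi}\,(x^2-l_n^2)^{-1/4}\Big[\cos\chi_n(x)+O\Big(\frac{x^2}{(x^2-l_n^2)^{3/2}}\Big)\Big],
\end{equation}
where $\chi_n(x)=\sqrt{x^2-l_n^2}-|l_n|\arccos(|l_n|/x)-\pi/4$. The differentiated formula holds with the same relative error. Note that $\chi_n'(k)=L_n$. Whenever the error at $x=kr_1$ is $o(1)$, Lommel's integral gives
\begin{equation}\label{lommel}
\int_0^{r_1}J_{|l_n|}(kr)^2\,r\,dr=(1+o(1))\frac{\sqrt{r_1^2-s_n^2}}{\pi k}.
\end{equation}

Fix an integer $p$, as large as needed below. Call $(\kappa,\alpha)$ {\it admissible} if $||t_n|-\kappa|\ge\kappa^{-20}$ for all $n$. Call it {\it regular} if, in addition,
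\begin{equation}\label{nonres}
\Big|\sum_n\xi_nL_n\Big|\ge q^{-1/8}
\end{equation}
for every integer vector $\xi\ne0$ with $\sum|\xi_n|\le p$. Divide the $k$ axis into intervals $[k_0,k_0+\ell]$ of length $\ell=q^{1/4}$. Such an interval is regular for the sector $j$ if $(k_0/q,j/q)$ is regular. On it $\chi_n''=O(q^{-1+o(1)})$, so the phases are linear up to $O(q^{-1/2+o(1)})$. Hence
\begin{equation}\label{phase}
\frac1\ell\int_{k_0}^{k_0+\ell}e^{i\sum\xi_n\chi_n(k)}dk=O(q^{-1/8})
\end{equation}
for the same vectors $\xi$.

\medskip\noindent{\bf Lemma 1.} {\it All but $o(K^2)$ levels $k\le K$ have the following properties.

(a) $0<j<q/2$, $k\ge qm^{1/2}$, and $k$ lies in a regular interval.

(b) The irregular intervals of the sector $j$ cover at most a length $q/m$ of $[qm^{1/4},K]$.

(c) The region $r>1$ and the closed channels in $r<1$ contribute $o(1)$ to $\int|u|^2$, and $\sum_{\rm open}L_nc_n^2=1+o(1)$.}

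\noindent{\it Proof.} Each sector has $O(m^2)$ levels per unit interval of $k$. Indeed, by domain monotonicity their number is at most that of the disc levels of this sector in an interval of length $O(m)$. Only $O(m)$ values of $l_n$ contribute, and consecutive Bessel zeros are more than $3$ apart.

Consider the rectangle $m^{1/4}\le\kappa\le m$, $0\le\alpha\le1$. Its inadmissible part has area $O(m^{-4})$. For a fixed $\xi$, form the product over all signs on the support of $\xi$,
\[
Q_\xi(\kappa,\alpha)=\prod_{\pm}\ \sum_n\pm\xi_n\sqrt{\kappa^2-t_n^2}.
\]
This is a polynomial with integer coefficients and degree at most $2^p$. It is not zero, because for $0<\alpha<1/2$ the square roots have distinct branch points and are linearly independent. Its maximum on $[0,1]^2$ is therefore bounded below in terms of $p$.

Failure of (\ref{nonres}) implies $|Q_\xi|\le q^{-1/8+o(1)}$. The Remez inequality \cite{Remez} says that a polynomial of degree $g$ is smaller than $\epsilon$ times its maximum on a fraction $O(\epsilon^{1/g})$ of a rectangle. There are only $q^{o(1)}$ vectors $\xi$, so the irregular set has area $O(m^{-4})$.

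The defining inequalities are stable, up to a factor $2$, under changes of $\kappa$ and $\alpha$ by $q^{-3/4}$. Thus the irregular intervals in $[qm^{1/4},K]$, summed over all sectors, have length $O(q^2m^{-4})$ and contain $O(q^2m^{-2})$ levels. Property (b) fails in $O(qm^{-3})$ sectors, which contain $O(q^2)$ levels. The sectors $0,q/2$ and the range $k<qm^{1/2}$ also contain $o(K^2)$ levels. This proves (a) and (b).

The Dirichlet heat kernel is bounded by the free one. At time $K^{-2}$ this gives $\sum_{k\le K}|u|^2\lesssim K^2$ pointwise. So all but $O(K^2q^{-1/4})$ states have mass at most $q^{-1/4}$ in $r>1-q^{-1/2}$.

For $0<x\le l$ the function $y=xJ_l'/J_l$ obeys $xy'=l^2-x^2-y^2$. It starts above $\sqrt{l^2-x^2}$, and this equation prevents it from crossing that decreasing curve. In a closed channel we therefore have
\[
J_{|l_n|}(kr)\le\exp(-q^{1/2-o(1)})\,J_{|l_n|}\big(k(r+q^{-1/2})\big),\qquad r\le1-q^{-1/2}.
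\]
The closed channels thus have mass $o(1)$ in the rest of the disc as well. By (\ref{lommel}), the open channels have mass $(4\pi+o(1))\sum L_nc_n^2$. This proves (c). $\Box$

\medskip
We call these levels {\it retained}. To find the equation for their amplitudes, we use the coordinates $x=q\theta$, $y=q(r-1)$. The wall becomes exactly the graph $\Gamma:\ y=w(x)$. Let $G_Y=\{|x|<\pi,\ -Y<y<w(x)\}$.

For admissible $(\kappa,\alpha)$ with $\kappa\ge2$, consider the flat grating problem
\[
(\partial_x^2+\partial_y^2+\kappa^2)v=0,\qquad v|_\Gamma=0,\qquad v(x+2\pi,y)=e^{2\pi i\alpha}v(x,y),
\]
where, for $y\le0$,
\begin{equation}\label{ray}
v=\sum_{\rm open}L_n^{-1/2}\big(a_ne^{i\kappa L_ny}+a_n'e^{-i\kappa L_ny}\big)e^{it_nx}+\sum_{\rm closed}g_ne^{\gamma_ny}e^{it_nx}.
\end{equation}
Here $\gamma_n=\sqrt{t_n^2-\kappa^2}\ge\kappa^{-10}$. The corners of the wall have interior angles below $\pi$, so solutions are locally in $H^2$ \cite{Grisvard}. The following estimate rests on the standard Rellich argument for rough surfaces \cite{Rellich}.

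\medskip\noindent{\bf Lemma 2.} {\it For every $a$ there is a unique solution, and $a'=Sa$ with $S=S(\kappa,\alpha)$ unitary. Let $\phi\in H^2(G_Y)$ obey the same periodicity and wall conditions. Let $b,b'$ be the amplitudes in (\ref{ray}) that reproduce the Cauchy data of its open components on $y=-Y$. Let $Z$ be the $L^2$ norm, on that line, of the gradient of its closed components. Then, for a constant $C$,
\begin{equation}\label{recip}
|Sb-b'|\le\kappa^C\Big((1+Y)\|(\partial_x^2+\partial_y^2+\kappa^2)\phi\|_{L^2(G_Y)}+e^{-Y\kappa^{-10}}Z\Big).
\end{equation}}

\noindent{\it Proof.} Flux conservation gives $|a'|=|a|$. Let $\mathbf n$ be the outer normal; its component $\mathbf n_y$ is bounded below on $\Gamma$. Multiply the equation by $\bar v_y$, and then by $y\bar v_y$, and integrate over $G_0$. We obtain
\begin{align*}
\int_\Gamma\mathbf n_y|\partial_{\mathbf n}v|^2&=4\pi\kappa^2\sum_{\rm open}L_n(|a_n|^2+|a_n'|^2),\\
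2\int_{G_0}|v_y|^2&=\int_\Gamma y\,\mathbf n_y|\partial_{\mathbf n}v|^2-{\rm Re}\int_{y=0}\bar vv_y.
\end{align*}
In the last term the closed channels contribute negatively, and the open ones contribute $O(\kappa|a|^2)$. Hence $\|v_y\|_{L^2(G_0)}\lesssim\kappa|a|$. Since $v$ vanishes on $\Gamma$, the same bound holds for $\|v\|_{L^2(G_0)}$ and for $(\sum|g_n|^2)^{1/2}$.

This proves uniqueness, and existence follows from the Fredholm alternative. By (\ref{ray}) and admissibility, $\|v\|_{L^2(G_Y)}\le\kappa^C(1+Y)|a|$.

Now apply Green's formula to $\phi$ and $\bar v$. The open channels on $y=-Y$ contribute a term of modulus $4\pi\kappa|\langle a,b-S^*b'\rangle|$. The closed channels contribute $O(\kappa|a|e^{-Y\kappa^{-10}}Z)$. Taking the supremum over unit vectors $a$ gives (\ref{recip}). $\Box$

\medskip
On each regular interval we freeze $S=S(\kappa_0,\alpha)$, with $\kappa_0=k_0/q$. The numbers $s_n$ and $L_n$ vary there by only $q^{-3/4+o(1)}$, and we freeze them when convenient. Define
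\[
U(k)={\rm diag}(e^{2i\chi_n(k)})\,S,\qquad a_n=e^{i\chi_n(k)}c_n.
\]

\medskip\noindent{\bf Lemma 3.} {\it Every retained level satisfies $|U(k)a-a|=O(q^{-1/5})$.}

\noindent{\it Proof.} Take $\phi=u$ and $Y=q^{1/100}$ in Lemma 2. The Helmholtz equation gives
\[
(\partial_x^2+\partial_y^2+\kappa_0^2)u=(\kappa_0^2-\kappa^2)u-\frac{u_y}{q+y}+\big(1-(1+y/q)^{-2}\big)u_{xx}.
\]
Each of the $q$ cells carries the same mass, so $\|u\|^2_{L^2(G_{Y+1})}\lesssim q$. Local elliptic estimates are uniform in $q$ in these coordinates. They bound $\|u\|_{H^2(G_Y)}$ and $Z$ by $q^{1/2+o(1)}$. Since $|\kappa-\kappa_0|\le q^{-3/4}$, the right side above has norm at most $q^{-1/4+o(1)}$.

Lemma 1(c) gives $|c|\le q^{o(1)}$. By (\ref{debye}), the amplitudes on $y=-Y$ are $b=e^{i\chi(k)}c+O(q^{-1/2})$ and $b'=e^{-i\chi(k)}c+O(q^{-1/2})$. Now use (\ref{recip}). $\Box$

\medskip
We next show that the amplitudes spread over the whole energy surface, beginning with the classical motion. A ray crosses $y=0$ towards the wall at the point $x$, with tangential velocity $s\in(-1,1)$. Almost every such ray returns after finitely many transversal reflections, avoiding the corners, with tangential velocity $s'(x,s)$. We call these rays {\it proper}. The return map preserves $dx\,ds$ \cite{Feres,CM}. Therefore
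\[
\mathcal Ph(s)=\frac1{2\pi}\int_{-\pi}^{\pi}h(s'(x,s))\,dx
\]
is a Markov operator preserving $ds$. It is the operator of Feres' random billiard \cite{Feres}.

A dispersing reflection turns a flat or diverging wave front into a strictly diverging one, and free flight keeps it diverging \cite{CM}. Thus $\partial s'/\partial x\ne0$ on every proper ray. This has two consequences.

First, for almost every $s$ the distribution of $s'$ has no atoms. Second, $\mathcal P$ is ergodic. Indeed, $\mathcal Ph=h$ in $L^2$ implies $\iint|h(s')-h(s)|^2dx\,ds=0$. For any $s_0$, the ray that hits the bottom of a tooth is proper and has $s'=s_0$. Near this ray, $(x,s)\mapsto(s,s')$ is a local diffeomorphism. So $h$ is almost everywhere constant near each $s_0$, and hence on $(-1,1)$.

In the next two lemmas, $\kappa\to\infty$ along any sequence of admissible pairs. A function $h$ also denotes the matrix ${\rm diag}(h(s_n))$. We identify vectors with step functions on intervals of length $1/\kappa$ centered at the $s_n$.

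\medskip\noindent{\bf Lemma 4.} {\it The doubly stochastic matrices $(Ph)_n=\sum_{n'}|S_{n'n}|^2h_{n'}$ converge strongly to $\mathcal P$ in $L^2$.}

\noindent{\it Proof.} Both operators are contractions, so it is enough to take $h$ continuous on $[-1,1]$. The coherent states
\[
g_{x,s}(n)=(\pi\kappa)^{-1/4}\exp\big(-(t_n-\kappa s)^2/2\kappa-it_nx\big)
\]
satisfy $\frac\kappa{2\pi}\int_{-\pi}^\pi dx\int_{\mathbb R}ds\,g_{x,s}g_{x,s}^*=1$.

Fix a proper ray $(x,s)$. We use the Gaussian beam construction with transversal reflections \cite{beams}. For every $A$ it gives a function $\phi$, concentrated along the broken ray and vanishing on the wall, with Helmholtz residual $O(\kappa^{-A})$. We sum its translates with the factors required by periodicity.

On $y=0$, its Cauchy data are two Gaussian packets with tangential frequencies $\kappa s$ and $\kappa s'$. Their Fourier coefficients are negligible to order $\kappa^{-A}$ outside any fixed neighborhood of $s$ and $s'$. Choose the initial packet so that $b=g_{x,s}+o(1)$. Then $b'$ is concentrated on $s_n=s'+o(1)$, and $Z=O(\kappa^{-A})$. Lemma 2, with $Y=0$ and $A$ large, gives $Sg_{x,s}=b'+o(1)$. Hence
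\[
|S^*hS\,g_{x,s}-h(s'(x,s))\,g_{x,s}|\to0.
\]

Insert the resolution of the identity in $(Ph)_n=(S^*hS)_{nn}$. By Cauchy--Schwarz and dominated convergence,
\[
\sum_n\Big|(Ph)_n-\sqrt{\kappa/\pi}\int_{-1}^1e^{-\kappa(s-s_n)^2}\mathcal Ph(s)\,ds\Big|=o(\kappa).
\]
The kernel is an approximate identity. This gives convergence in $L^1$, and then in $L^2$ by boundedness. $\Box$

\medskip\noindent{\bf Lemma 5.} {\it Let $U=DS$, where $D$ is diagonal with independent uniform phases, and put $\tr=d^{-1}\Tr$. For continuous real $h$ and fixed $t\ge0$,
\[
\E\tr(hU^{-t}hU^t)\to\tfrac12\int_{-1}^1h\,\mathcal P^th\,ds.
\]}

\noindent{\it Proof.} Assume $|h|\le1$ and $t\ge1$. Split $[-1,1]$ into $B$ equal cells, and let $D_\beta$ be the part of $D$ belonging to the cell $\beta$. Put
\[
\mu=\frac1d\sum_n\max_\beta\sum_{n'\in\beta}|S_{n'n}|^2,\qquad\iota=\frac1d\sum_{n,n'}|S_{n'n}|^4.
\]
By Lemma 4 and the absence of atoms, $\limsup_\kappa\mu\to0$ as $B\to\infty$. Since $\iota\le\mu$ for every $B$, we have $\iota\to0$.

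We have $U^{-t}hU^t=V^*hV$, where
\[
V=\sum_\omega V_\omega,\qquad V_\omega=SD_{\omega_{t-1}}S\cdots D_{\omega_1}S,
\]
and $\omega$ runs over words of $t-1$ cells. Multiplying each $D_\beta$ by a separate common phase preserves the distribution. So $\E\tr(hV_\omega^*hV_{\omega'})=0$ unless $\omega'$ is a rearrangement of $\omega$. Write $V=V'+V''$, where $V'$ contains the words without repeated cells. The cross terms between $V'$ and $V''$ vanish on average.

Let $n_0,\dots,n_t$ be the Markov chain $P$, started from the uniform distribution. If $\omega'=\omega$ has no repetitions, we can average the factors $D_{\omega_i}$ one at a time. The result is the mean of $h(s_{n_0})h(s_{n_t})$ restricted to paths with $n_i\in\omega_i$.

Now let $\omega'\ne\omega$ be a rearrangement of such a word. Some two consecutive cells $\beta,\beta'$ of $\omega$ occur in the opposite order in $\omega'$. By cyclicity, the trace has the form
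\[
\tr(D_\beta^*S^*D_{\beta'}^*M_1D_\beta M_2D_{\beta'}M_3),
\]
where the $M_i$ are contractions independent of $D_\beta$ and $D_{\beta'}$. Averaging over these two matrices gives
\[
\frac1d\sum_{n\in\beta,\,n'\in\beta'}\overline{S_{n'n}}\,(M_1)_{n'n}(M_2)_{nn'}(M_3)_{n'n}.
\]
Each contraction satisfies $\sum|M_{nn'}|^4\le d$. By H\"older's inequality, the last expression is at most $\iota^{1/4}$ in modulus. For fixed $B$ and $t$, the sum of all such terms tends to zero.

The chain is stationary, so the probability that it repeats a cell is at most $t^2\mu$. The same calculation with $h=1$ gives $\E\tr(V'^*V')\ge1-t^2\mu-o(1)$. Since $V$ is unitary, $\E\tr(V''^*V'')\le t^2\mu+o(1)$. Thus $\E\tr(hV^*hV)$ differs from the mean of $h(s_{n_0})h(s_{n_t})$ by at most $2t^2\mu+o(1)$. Apply Lemma 4 and let $B\to\infty$. $\Box$

\medskip
We can now return to the true wave functions.

\medskip\noindent{\bf Lemma 6.} {\it After discarding $o(K^2)$ further levels, we have, weakly on $[-1,1]$,
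\begin{equation}\label{qe}
\sum_{\rm open}c_n^2\,\delta_{s_n}\to\frac2\pi\,ds.
\end{equation}}

\noindent{\it Proof.} Let $h$ be continuous and real, with $|h|\le1$ and $\int h\,ds=0$. We show that
\begin{equation}\label{var}
\sum_{\rm retained}|\langle a,ha\rangle|=o(K^2).
\end{equation}
Fix $0<\tau\le1/8$ and an integer $T$. Put $\eta=\tau/T$ and take $p\ge12T$. We work in one sector and one regular interval.

Consider first the levels with $k\in[k_1,k_1+\eta]$. In $L^2([0,1],r\,dr)$, integration by parts gives
\[
\|J_l'(kr)\|^2\le\|J_l(kr)\|^2+J_l(k)J_l'(k)/k.
\]
In an open channel the last term is negligible, by (\ref{debye}) and (\ref{lommel}). Hence $\|J_l(kr)-J_l(k_1r)\|\le2\eta\|J_l(k_1r)\|$.

Project the orthonormal states $u/\sqrt{4\pi}$ onto the normalized functions $J_{|l_n|}(k_1r)e^{il_n\theta}1_{r<1}$. By (\ref{lommel}), the coefficients are $L_n^{1/2}\sigma_nc_n$, with $|\sigma_n-1|\le2\eta+o(1)$. Set $\tilde a_n=e^{i\chi_n(k_1)}\sigma_nc_n$. This estimate and Bessel's inequality give
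\begin{equation}\label{bessel}
|\tilde a-a|\le4\eta|a|,\qquad\sum_{k\in[k_1,k_1+\eta]}\tilde a\tilde a^*\le L^{-1}.
\end{equation}
Put $\Lambda=\Tr L^{-3/2}$, which is at least $\Tr L^{-1}$ and at least $d$. Using (\ref{bessel}) with windows of length $1/8$, we find that $\sum|a|^2\lesssim\ell\Lambda$ over the whole regular interval.

Write $U=U(k_1)$ and
\[
X=\frac1T\sum_{t=0}^{T-1}U^{-t}hU^t,\qquad\Phi=\frac1T\sum_{t=0}^{T-1}U^t.
\]
Lemma 1(c) gives $|a|\ge1-o(1)$, and $\|U(k)-U\|\le3\eta$. By Lemma 3, $|U^ta-a|\le4\eta t|a|$. It follows that $|a-\Phi\tilde a|\le6\tau|a|$ and $|\langle a,(h-X)a\rangle|\le4\tau|a|^2$. Therefore
\[
|\langle a,ha\rangle|\le|a|\,|X\Phi\tilde a|+10\tau|a|^2.
\]
Average this over $k_1\in[k-\eta,k]$ and sum over the levels of the interval. Cauchy--Schwarz and (\ref{bessel}) give
\begin{equation}\label{cell}
\sum|\langle a,ha\rangle|\lesssim\Big(\frac{\ell\Lambda}{\eta}\int_{k_0-\eta}^{k_0+\ell}\Tr(X\Phi L^{-1}\Phi^*X)\,dk_1\Big)^{1/2}+\tau\ell\Lambda.
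\end{equation}

The trace is a trigonometric polynomial of degree at most $12T$ in the $\chi_n(k_1)$. The sum of the moduli of its coefficients is $q^{o(1)}$. By (\ref{phase}), its mean over $k_1$ equals its mean over independent phases, up to $o(1)$.

The change $U\to e^{i\vartheta}U$ preserves the latter distribution and leaves $X$ fixed. It therefore removes the cross terms between different powers in $\Phi$ and $\Phi^*$. By the matrix H\"older inequality and $\|X\|\le1$,
\begin{align*}
\E\Tr(X\Phi L^{-1}\Phi^*X)&=T^{-2}\sum_{t<T}\E\Tr(U^tL^{-1}U^{-t}X^2)\\
&\le T^{-1}\Lambda^{2/3}(\E\Tr X^2)^{1/3}\le T^{-1}\Lambda\,(\E\tr X^2)^{1/3}.
\end{align*}
By Lemma 5, uniformly over the intervals considered,
\[
\E\tr X^2\to\delta_T=\frac1{2T^2}\sum_{t,t'<T}\int h\,\mathcal P^{|t-t'|}h\,ds.
\]
The mean ergodic theorem gives $\delta_T\to0$ as $T\to\infty$. The right side of (\ref{cell}) is at most a constant times $\ell\Lambda(\tau^{-1/2}\delta_T^{1/6}+\tau+o(1))$.

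Finally, $\Lambda$ changes by a factor $1+o(1)$ when a regular pair $(\kappa,\alpha)$ moves by $q^{-3/4}$. Summing over sectors and regular intervals, we get
\[
\sum\ell\Lambda\lesssim q^2\int_0^m\!d\kappa\int_0^1\!\Lambda\,d\alpha=q^2\int_0^m\!\kappa\,d\kappa\int_{-1}^1\frac{ds}{(1-s^2)^{3/4}}\lesssim K^2.
\]
Let $q\to\infty$, then $T\to\infty$, and then $\tau\to0$. This proves (\ref{var}).

Apply (\ref{var}) to multiples of $h=g-\frac2\pi(\int g)\sqrt{1-s^2}$, for a countable dense set of continuous functions $g$ that includes $1$. Together with $\sum L_nc_n^2\to1$, this gives (\ref{qe}). $\Box$

\medskip
Let $\mathcal G_q$ consist of the levels that survive Lemmas 1 and 6. By the diagonal argument, we may assume that they are retained for every fixed $p$ once $q$ is large. We now prove that their amplitude distribution is Gaussian, which is statement (i). By (\ref{qe}), $\sum c_n^2$ is bounded and $\max|c_n|\to0$.

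Fix $\epsilon>0$ and write $P=(r,\theta)$. We exclude the points with $r\notin[\epsilon,1-\epsilon]$, which have probability $O(\epsilon)+o(1)$. Let $kr_0$ be the left end of the interval of length $\ell$ that contains $kr$. By Lemma 1(b), this interval is regular with probability $1-o(1)$, and we exclude the other intervals.

Keep only the channels with $|s_n|\le r_0-\epsilon$. An omitted open channel is evaluated at radii below $\min(1,|s_n|+2\epsilon)$. By angular orthogonality, (\ref{lommel}) and Lemma 1(c), the omitted part of $F_N(z)$ has mean square $O(\sqrt\epsilon)+o(1)$ for each fixed $z$. By (\ref{debye}), the remaining part equals, up to $o(1)$,
\begin{equation}\label{local}
\sqrt2\sum_{|s_n|\le r_0-\epsilon}\frac{c_n}{(r_0^2-s_n^2)^{1/4}}\cos\Big(\chi_n(kr)+z_1\sqrt{1-s_n^2/r_0^2}\Big)\sin\Big(l_n\theta+\frac{z_2s_n}{r_0}\Big).
\end{equation}

Condition on $\theta$ and $r_0$. The density of $kr$ in its interval is uniform up to a relative error $q^{-3/4+o(1)}$. A joint moment of (\ref{local}) of fixed order contains only $q^{o(1)}$ terms. By (\ref{phase}), we may replace the $\chi_n(kr)$ in it by independent uniform phases, with an error $o(1)$.

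The summands are then independent, centered and uniformly small. Their covariance at $z,z'$, with $\zeta=z-z'$, is
\[
\frac12\sum_n\frac{c_n^2\cos\big(\zeta_1\sqrt{1-s_n^2/r_0^2}\big)}{\sqrt{r_0^2-s_n^2}}\Big[\cos\frac{\zeta_2s_n}{r_0}-\cos\Big(2l_n\theta+\frac{(z_2+z_2')s_n}{r_0}\Big)\Big].
\]
The numbers $|l_n|$ are distinct, because $0<j<q/2$. The terms containing $\theta$ are therefore orthogonal on $(0,\pi)$, and their sum has mean square $O(\epsilon^{-2}\sum c_n^4)\to0$. By (\ref{qe}), the other terms tend to
\begin{equation}\label{cov}
\frac1\pi\int_{|s|\le r-\epsilon}\frac{\cos\big(\zeta_1\sqrt{1-s^2/r^2}\big)\cos(\zeta_2s/r)}{\sqrt{r^2-s^2}}\,ds.
\end{equation}

All conditional moments are bounded, so the moments of (\ref{local}) converge to those of a mixture, over $r$, of Gaussian fields with covariance (\ref{cov}). This mixture has bounded conditional variance and is determined by its moments. As $\epsilon\to0$, the substitution $s=r\cos\vartheta$ turns (\ref{cov}) into $J_0(|\zeta|)$ for every $r$.

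This proves convergence of the finite-dimensional distributions. The mean $L^2$ norm of $F_N$ on any fixed disc is bounded, and with probability $1-o(1)$ the field solves $\Delta F_N+F_N=0$ there. Interior elliptic estimates give tightness in $C^2$, and (i) follows.

We turn to the number of nodal domains. Let $D(P)$ be the domain containing $P$. Since $\aleph_N=\int_{\Omega_q}|D(P)|^{-1}dP$, Eq.~(\ref{weyl}) gives
\begin{equation}\label{count}
\frac{\aleph_N}{N}=(4\pi+o(1))\,\E_P\frac1{k_N^2|D(P)|}.
\end{equation}
The Faber--Krahn inequality gives $k_N^2|D|\ge\pi j_{01}^2$ for every domain, including those touching the wall. The variable in (\ref{count}) is therefore bounded. The same counting identity for $F$, with stationarity and dominated convergence, gives
\begin{equation}\label{nu}
\nu=4\pi\,\E\big[|D_0|^{-1};\ D_0\ {\rm bounded}\big].
\end{equation}

Almost surely, $D_0$ is either bounded or of infinite area. To see this, tile the plane by translates $Q'$ of a unit square $Q$, and sum over the domains $D$ of finite area. By stationarity,
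\begin{align*}
\E\Big[\frac{|\partial D_0|}{|D_0|};\,|D_0|<\infty\Big]&=\sum_{Q'}\E\sum_D\frac{|D\cap Q|\,|\partial D\cap Q'|}{|D|}\\
&=\sum_{Q'}\E\sum_D\frac{|D\cap Q'|\,|\partial D\cap Q|}{|D|}=\E\sum_D|\partial D\cap Q|.
\end{align*}
The last quantity is at most twice the mean nodal length in $Q$, which is finite. An unbounded domain of finite area has infinite perimeter, because its boundary meets the circles $|z|=t$ for a set of radii of infinite measure. Such a $D_0$ therefore has probability zero.

By (i) and Skorokhod's theorem, we can couple the fields so that $F_N\to F$ almost surely in $C^2$ on every disc. Almost surely $F(0)\ne0$ and $F$ has no singular zeros, since $(F,\nabla F)$ is a nondegenerate Gaussian vector. There are two cases.

If $D_0$ is bounded, its boundary curves persist under small $C^1$ perturbations. Hence $k_N^2|D(P)|\to|D_0|$ and $k_N|\partial D(P)|\to|\partial D_0|$. If $D_0$ has infinite area, each of its compact connected subsets containing the origin eventually lies in the rescaled $D(P)$. Hence $k_N^2|D(P)|\to\infty$. Bounded convergence in (\ref{count}), together with (\ref{nu}), proves (ii).

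The areas and perimeters are treated in the same way. For any bounded continuous $\varphi$,
\[
\frac1N\sum_D\varphi(k_N^2|D|,k_N|\partial D|)=(4\pi+o(1))\,\E_P\frac{\varphi(k_N^2|D(P)|,k_N|\partial D(P)|)}{k_N^2|D(P)|}.
\]
The two cases above identify the limit of the right side. Division by $\aleph_N/N\to\nu>0$ proves (iii) and completes the proof of the theorem. $\Box$

\medskip
In summary, almost all wave functions of the billiards $\Omega_q$, in the range $q\ll k\le q^{1+o(1)}$, are locally Gaussian and have $(\nu+o(1))N$ nodal domains. The constant does not depend on the shape of the teeth, and neither do the limiting distributions of areas and perimeters. For this family, the linear law observed in \cite{SHS} is thus a theorem, and its coefficient is exactly the random wave constant.

The proof uses the periodicity of the wall and the joint limit. It does not treat $N\to\infty$ in one fixed billiard, or the nonperiodic wall of the experiment. It also does not compute $\nu$ or the exponents $\tau,\tau'$ of the limiting distributions, whose percolation values remain a conjecture about $F$.

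\end{document}
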